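\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{strat}[equation]{Strategy}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\newcommand{\C}{\mathscr{C}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\hMod}{\widehat{\mathrm{Mod}}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\F}{\mathbb{F}}
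\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\title{Tensor-triangular rigidity of Lubin--Tate theory and its fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the chromatic filtration of a symmetric monoidal stable $\infty$-category is determined by its tensor-triangulated homotopy category at the prime $2$, and by its symmetric monoidal homotopy $(p-1)$-category at any prime $p$. We deduce that the same data determine the category of modules over any pro-Galois extension of the $K(n)$-local sphere, up to an unramified twist. In particular, Lubin--Tate theory over $\overline{\F}_2$ and its fixed points for all closed subgroups of the Morava stabilizer group are strongly tensor-triangular rigid at every height.
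\end{abstract}

\maketitle

\section{Introduction}

Passing from a stable $\infty$-category to its homotopy category discards all higher coherence, yet sometimes nothing is lost. Schwede~\cite{Schwede} proved that every enhancement of the stable homotopy category is equivalent to the $\infty$-category of spectra. Categories with this property are called \emph{rigid}, and an enhancement inequivalent to the given one is called \emph{exotic}.

Most categories of interest also have a tensor product. Balchin, Roitzheim and Williamson~\cite{BRW} asked when the tensor-triangulated homotopy category determines the enhancement, and called this property \emph{tensor-triangular rigidity}, or tt-rigidity. Their main theorem reduces the question for the $E(n)$-local category $L_n\Sp$ to the $K(i)$-local categories with $i\leqslant n$.

The published results in chromatic homotopy theory are as follows. The $E(1)$-local and $K(1)$-local categories are rigid at the prime $2$, by work of Roitzheim~\cite{Roitzheim} and Ishak~\cite{Ishak}. In the other direction, $L_n\Sp$ has an exotic model when $2p-2>n^2+n$, by Patchkoria--Pstr\k{a}gowski~\cite{PP}. Barkan~\cite{Barkan} showed that this model is tensor-triangular when $2p-2>n^2+3n$. He also found such models for modules over Lubin--Tate theory at large primes, and for $K$-theory at all odd primes.

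These exotic models are linear over $\Z$, so they have lost the chromatic filtration. Our first theorem shows that a bounded amount of structure prevents this. The bound is independent of the height, and there is no finiteness assumption on the categories.

\begin{thm*}[Proposition~\ref{transport}, Corollary~\ref{filtration}]
Let $\C$ and $\D$ be $p$-local presentable stable closed symmetric monoidal $\infty$-categories, and let $\Phi\colon h\C\to h\D$ be a tensor-triangulated equivalence. If $p$ is odd, assume that $\Phi$ comes from a symmetric monoidal equivalence of homotopy $(p-1)$-categories. Then, for all $n\geqslant1$, $\Phi$ identifies the $L_n^f$-local objects of $\C$ and $\D$, and likewise their $T(n)$-local objects.
\end{thm*}

At the prime $2$ the mechanism is elementary. Put $B_1=\unit/2$, and let $B_{n+1}$ be the cone of $1-\sigma$ on $B_n\otimes B_n$, where $\sigma$ is the symmetry. This makes sense in any tensor-triangulated category. We show that an object $X$ is $L_{n-1}^f$-local exactly when some tensor power of the map $\unit\to B_n$ vanishes on $X$. The same objects recover the ideals $(p,v_1,\dots,v_{n-1})$ of a Landweber exact ring (Theorem~\ref{ideals}).

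This leads to our main theorem. Let $E$ be Lubin--Tate theory of height $n$ over $\overline{\F}_p$, let $\bS$ be the Morava stabilizer group, and put $\bG=\bS\rtimes\Gal(\overline{\F}_p/\F_p)$. The rings $E^{hG}$, for $G\subseteq\bG$ closed, are the connected pro-finite covers of the $K(n)$-local sphere. An \emph{unramified twist} of $G$ is obtained by changing $G$ while keeping both $G\cap\bS$ and the image in the Galois group fixed (Definition~\ref{twist}).

\begin{thm*}[Theorem~\ref{main}, Corollary~\ref{rigid}]
Let $G\subseteq\bG$ be closed, let $\C$ be the category of $E^{hG}$-modules or of $K(n)$-local $E^{hG}$-modules, and let $\Phi\colon h\C\to h\D$ be as above. Then $\D$ is symmetric monoidally equivalent to the corresponding category for an unramified twist of $G$. If $G\subseteq\bS$ or $G\supseteq\bS$, then $\D$ is symmetric monoidally equivalent to $\C$.
\end{thm*}

At the prime $2$ this proves strong tt-rigidity, at every height, for $E$ itself and for all the higher real $K$-theories $E^{hG}$ with $G\subseteq\bS$ finite. Taking $G=\bG$, we find that $L_{K(n)}\Sp$ and $L_n\Sp$ are determined at every prime by their triangulations and symmetric monoidal homotopy $(p-1)$-categories (Corollary~\ref{En}). Barkan's examples show that the number $p-1$ is optimal for $p=3$, and that it is within one of optimal for recovering the filtration at larger primes (Example~\ref{barkan}).

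Three questions are left open. At odd primes we use more than the homotopy category, so we do not settle tt-rigidity of $L_n\Sp$ there. We do not determine which unramified twists occur. Finally, we do not know whether the $T(n)$-local category is tt-rigid for $n\geqslant2$.

The method has several sources. W\"urgler~\cite{Wurgler} found that the classes $v_n$ measure the failure of commutativity of Morava $K$-theory at $2$, and Strickland~\cite{Strickland} explained this by a power operation. The closest earlier argument is that of Barkan~\cite[Corollary F]{Barkan}, who used W\"urgler's formula to show that $KU_{(2)}$-modules are not algebraic as a tensor-triangulated category. The objects $B_n$ are modelled on Brown--Gitler spectra. Iterating the first Dyer--Lashof operation is the idea behind the Hopkins--Mahowald description of $H\F_p$ as a Thom spectrum; see \cite{Mahowald} and \cite[Chapter III]{BMMS}. Hahn~\cite{Hahn} also uses the weight $p$ power operation to move from one height to the next.

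\subsection*{Conventions}
We fix a prime $p$, and all spectra are $p$-local. A \emph{tt-$\infty$-category} is a $p$-local presentable stable closed symmetric monoidal $\infty$-category~\cite{HA}. For such a $\C$ we write $X\mapsto X_\C$ for the unique colimit-preserving symmetric monoidal functor $\Sp\to\C$. Its right adjoint is $U=\map(\unit,-)$, and we put $\pi_*Y=\pi_*UY$. If $X$ is finite, then $U(Y\otimes X_\C)\simeq UY\otimes X$.

A \emph{tt-functor} is an exact symmetric monoidal functor of tensor-triangulated categories. A tt-equivalence $\Phi$ gives natural multiplicative isomorphisms $\pi_*Y\cong\pi_*\Phi Y$. A \emph{ring object} is a commutative monoid in the homotopy category. An object is \emph{pointed} if it comes with a map from $\unit$, and pointed maps respect this map up to homotopy. We write $\langle Y\rangle$ for the thick tensor ideal generated by $Y$.

We put $H=K(\infty)=H\F_p$ and $K(0)=H\Q$. We let $F(n)$ be a finite spectrum of type $n$, and $L_n^f$ the finite localization~\cite{Miller} which kills $F(n+1)$. We put $T(n)=L_n^fF(n)$. An object $Y\in\C$ is \emph{$L_n^f$-local} if $Y\otimes F(n+1)_\C=0$. We write $L_{T(n)}\C$ for the Bousfield localization of $\C$ which kills the objects $Y$ with $Y\otimes T(n)_\C=0$.

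\section{Levels of rigidity}

This section extends one of the notions of \cite{BRW} so that all primes can be treated together. We write $h_m\C$ for the homotopy $m$-category of $\C$. Its mapping spaces are the $(m-1)$-truncations of those of $\C$, so that $h_1\C=h\C$.

\begin{defn}
Let $\C$ and $\D$ be tt-$\infty$-categories and let $m\geqslant1$.
\begin{itemize}
\item A tt-equivalence $h\C\to h\D$ has \emph{level $m$} if its underlying symmetric monoidal functor is induced by a symmetric monoidal equivalence $h_m\C\to h_m\D$.
\item $\C$ is \emph{strongly tt-rigid at level $m$} if, whenever there is a tt-equivalence $h\C\to h\D$ of level $m$, there is a symmetric monoidal equivalence $\C\simeq\D$.
\end{itemize}
\end{defn}

Every tt-equivalence has level $1$, and rigidity at level $1$ is strong tt-rigidity in the sense of \cite[Definition 2.3]{BRW}. The next two examples show what is needed to recover the chromatic filtration.

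\begin{ex}
Without the tensor product, height is invisible even at the prime $2$. The homotopy category of $K(n)$-modules is triangulated equivalent to the derived category of the graded field $K(n)_*$~\cite[Remark 2.5]{SS}. The homotopy category of $KU_{(2)}$-modules is equivalent, as a category, to the derived category of $\pi_*KU_{(2)}$~\cite{PP}.
\end{ex}

\begin{ex}\label{barkan}
For $p$ odd, there is a tt-equivalence between the homotopy category of $KU_{(p)}$-modules and the derived category of $\pi_*KU_{(p)}$~\cite[Corollary F]{Barkan}. For $p\geqslant5$, apply \cite[Theorem C]{Barkan} to the Adams summand $R$ of $p$-complete $K$-theory. This gives a symmetric monoidal equivalence between the homotopy $(p-3)$-categories of $R$-modules and of differential graded $\pi_*R$-modules. In both cases the unit is $L_1^f$-local on the topological side and is not $L_1^f$-local on the algebraic side. So $p-1$ cannot be lowered to $p-3$ in Corollary~\ref{noexact} when $p\geqslant5$, and it cannot be lowered at all when $p=3$.
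\end{ex}

\section{Recovering the chromatic filtration}

We recover the filtration from a sequence of pointed finite spectra. These are constructed in Section~\ref{sec:test}. In Section~\ref{sec:transport} we show that they can be carried along equivalences of level $p-1$, and in Section~\ref{sec:invariance} we draw the consequences.

\subsection{The test spectra}\label{sec:test}

Let $BC_p^{(p-1)}$ be the $(p-1)$-skeleton of $BC_p$, in the standard cell structure with one cell in each dimension. For an object $X$ of a tt-$\infty$-category, cyclic permutation makes $X^{\otimes p}$ into a diagram on $BC_p$. We put
\[
DX=\operatorname*{colim}_{BC_p^{(p-1)}}X^{\otimes p}.
\]
If $X$ is pointed, then the canonical map $X^{\otimes p}\to DX$ makes $DX$ pointed, and there is a pointed map $X\to X^{\otimes p}\to DX$. The functor $X\mapsto X_\C$ commutes with $D$. For $p=2$ the skeleton is a circle, and $DX$ is the cofibre of $1-\sigma$ on $X\otimes X$.

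\begin{defn}
Let $B_1=S^0/p$ and $B_{n+1}=DB_n$. We write $f_n\colon S^0\to B_n$ for the point.
\end{defn}

Let $Q_j$ be the Milnor primitive of degree $2p^j-1$.

\begin{lem}\label{homology}
Let $n\geqslant1$.
\begin{enumerate}[label=(\roman*)]
\item $B_n$ is finite, with cells in dimensions $0$ to $2p^{n-1}-1$. The group $H_0(B_n)$ is one-dimensional and is generated by $f_n$.
\item There is a pointed map $\beta_n\colon B_n\to H$ with $Q_{n-1}\beta_n\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $X$ has cells in dimensions $0$ to $d$, then $DX$ has cells in dimensions $0$ to $pd+p-1$. Moreover $H_0(DX)$ is the group of $C_p$-coinvariants of $H_0(X)^{\otimes p}$. This gives (i) by induction.

For (ii), let $\beta_1$ extend the unit of $H$. Let $\beta_{n+1}$ be the composite
\[
DB_n\longrightarrow(H^{\otimes p})_{hC_p}\longrightarrow H
\]
given by $\beta_n$ and the $\mathbb{E}_\infty$-structure of $H$. Let $\bar\tau_j\in H_{2p^j-1}(H)$ be the conjugate of Milnor's generator $\tau_j$, or of $\xi_{j+1}$ if $p=2$. We claim that $\bar\tau_{n-1}$ lies in the image of $(\beta_n)_*$. This is clear for $n=1$.

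Suppose that $z\in H_*(B_n)$ maps to $\bar\tau_{n-1}$. The generator $e_{p-1}$ of $H_{p-1}(BC_p)$ is supported on the skeleton, so there is a class $e_{p-1}\otimes z^{\otimes p}$ in $H_*(DB_n)$. By the definition of the Dyer--Lashof operations, its image in $H_*(H)$ is a unit multiple of $Q^s\bar\tau_{n-1}$. Here $s=p^{n-1}$ if $p$ is odd and $s=2^n$ if $p=2$. Steinberger proved that this class is $\bar\tau_n$~\cite[Theorems III.2.2 and III.2.3]{BMMS}, and the claim follows. Since $Q_{n-1}$ pairs nontrivially with $\bar\tau_{n-1}$, we get $Q_{n-1}\beta_n\neq0$.
\end{proof}

The spectrum $BP$ is an $\mathbb{E}_4$-ring~\cite{BM}. Put $v_0=p$ and $I_n=(v_0,\dots,v_{n-1})$, and let
\[
P(n)=BP/v_0\otimes_{BP}\dots\otimes_{BP}BP/v_{n-1}.
\]
We use the following standard facts. We have $\pi_*P(n)=BP_*/I_n$, and $P(n)$ has a unital multiplication~\cite{Strickland}. There are pointed maps $P(n)\to K(j)$ for $n\leqslant j\leqslant\infty$. For $n\geqslant1$, the first $k$-invariant of $P(n)$ is that of connective Morava $K$-theory, namely a unit multiple of $Q_n$.

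\begin{prop}\label{test}
Let $n\geqslant1$.
\begin{enumerate}[label=(\roman*)]
\item For every $N\geqslant1$ there is a pointed map $B_n^{\otimes N}\to P(n)$.
\item For some $N$, the ideal $I_n$ annihilates the class of $f_n^{\otimes N}$ in $BP_*(B_n^{\otimes N})$.
\item For $0\leqslant j\leqslant\infty$, we have $K(j)_*f_n=0$ if and only if $j<n$.
\end{enumerate}
\end{prop}

\begin{proof}
The fibre of $P(n)\to H$ is $(2p^n-2)$-connective, and $B_n$ has dimension $2p^{n-1}-1\leqslant 2p^n-2$. So $\beta_n$ lifts to a pointed map $B_n\to P(n)$. Multiplying copies of it gives (i).

For (ii), we first show that $v_n$ annihilates the class of $f_{n+1}$ in $P(n)_*(B_{n+1})$. Put $d=2p^n-2$. As $B_{n+1}$ is connective, only the first two Postnikov layers of $P(n)$ contribute in degree $d$. We get an exact sequence
\[
H_{d+1}(B_{n+1})\longrightarrow H_0(B_{n+1})\longrightarrow P(n)_d(B_{n+1}),
\]
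in which the second map sends $f_{n+1}$ to $v_nf_{n+1}$. Up to a unit, the first map is dual to $Q_n\colon H^0(B_{n+1})\to H^{d+1}(B_{n+1})$. It is therefore surjective by Lemma~\ref{homology}, and so $v_nf_{n+1}=0$.

Now (ii) holds for $n=1$ with $N=1$. Suppose that it holds for $n$ and $N$. For each $i<n$ there is then a pointed $BP$-module map $BP/v_i\to BP\otimes B_n^{\otimes N}$. The tensor product of these over $BP$ is a pointed $BP$-module map $P(n)\to BP\otimes B_n^{\otimes nN}$. Hence $v_n$, as well as $I_n$, annihilates the point in $BP_*(B_n^{\otimes nN}\otimes B_{n+1})$. The pointed map $B_n\to B_{n+1}$ now gives (ii) for $n+1$.

If $j\geqslant n$, there is a pointed map $B_n\to K(j)$ by (i), so $K(j)_*f_n\neq0$. If $j<n$, then $v_j$ is invertible in $K(j)_*$ and annihilates $f_n^{\otimes N}$ by (ii). The K\"unneth theorem gives $K(j)_*f_n=0$. This proves (iii).
\end{proof}

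We use the nilpotence theorem in the following form~\cite[Theorem 3]{HS}. If $f$ is a map with finite source and $K(j)_*f=0$ for all $0\leqslant j\leqslant\infty$, then some tensor power of $f$ is null.

\begin{lem}\label{nilpotence}
Let $n\geqslant1$. There is an $m\geqslant1$ with the following property.
\begin{enumerate}[label=(\roman*)]
\item The map $f_n^{\otimes m}$ factors through a finite spectrum $F_0$ of type at least $n$.
\end{enumerate}
Moreover, the following holds for every $m\geqslant1$.
\begin{enumerate}[label=(\roman*),resume]
\item Let $\xi\colon Y\to S^0$ be the fibre of $f_n^{\otimes m}$, and let $F$ be finite of type at least $n$. Then $\xi^{\otimes N}\otimes F=0$ for some $N$.
\end{enumerate}
\end{lem}

\begin{proof}
The composite $S^0\to B_n\to L_{n-1}^fB_n$ is zero in $K(j)$-homology for all $j$. For $j<n$ this is Proposition~\ref{test}(iii), and for $j\geqslant n$ the target is acyclic. Since $L_{n-1}^f$ is smashing, some $f_n^{\otimes m}$ becomes null in $L_{n-1}^f(B_n^{\otimes m})$. It therefore lifts to the fibre of the localization map. That fibre is a filtered colimit of finite spectra of type at least $n$, which gives (i).

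For (ii), consider the composite of $\xi$ with the unit of $F\otimes F^\vee$. It is zero in $K(j)$-homology for $j<n$, because $F$ is acyclic. It is zero for $j\geqslant n$, because $K(j)_*f_n^{\otimes m}$ is injective. So some tensor power of it is null. Composing with the multiplication of $F\otimes F^\vee$ and taking the adjoint gives $\xi^{\otimes N}\otimes F=0$.
\end{proof}

\begin{prop}\label{criterion}
An object $X$ of a tt-$\infty$-category $\C$ is $L_{n-1}^f$-local if and only if $(f_n^{\otimes m})_\C\otimes X=0$ for some $m$.
\end{prop}

\begin{proof}
If $X$ is local, then $(F_0)_\C\otimes X=0$, and we apply Lemma~\ref{nilpotence}(i). Conversely, suppose that the map vanishes. Then the identity of $X$ factors through $\xi_\C\otimes X$, and so through $\xi_\C^{\otimes N}\otimes X$ for every $N$. By Lemma~\ref{nilpotence}(ii), the identity of $F(n)_\C\otimes X$ is zero.
\end{proof}

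\subsection{Transporting the test spectra}\label{sec:transport}

Let $\Sp^\omega$ denote the category of finite spectra.

\begin{defn}
Let $\T$ be a tensor-triangulated category. Two tt-functors $L,L'\colon h\Sp^\omega\to\T$ are \emph{matched} if, for every $n$, there are pointed maps $LB_n\to L'B_n$ and $L'B_n\to LB_n$. A tt-equivalence $\Phi\colon h\C\to h\D$ is \emph{chromatic} if the functors $X\mapsto\Phi(X_\C)$ and $X\mapsto X_\D$ are matched.
\end{defn}

\begin{prop}\label{transport}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $p=2$, then any two tt-functors $h\Sp^\omega\to\T$ are matched.
\item Let $p$ be any prime, and let $\Psi\colon h_{p-1}\C\to h_{p-1}\D$ be a symmetric monoidal equivalence. Then there are pointed maps in both directions between $\Psi((B_n)_\C)$ and $(B_n)_\D$. In particular, every tt-equivalence of level $p-1$ is chromatic.
\end{enumerate}
\end{prop}

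\begin{proof}
In both parts it suffices, by symmetry, to construct a map in one direction. We use induction on $n$. For $n=1$ the source is a cone of $p$ on the unit, and $p$ annihilates the point of the target. So the map exists.

For (i), let $g\colon LB_n\to L'B_n$ be pointed. The map $g\otimes g$ commutes with the symmetry. Hence the composite
\[
LB_n\otimes LB_n\xrightarrow{g\otimes g}L'B_n\otimes L'B_n\longrightarrow L'B_{n+1}
\]
vanishes on precomposition with $1-\sigma$. It therefore extends over the cone $LB_{n+1}$, and any extension is pointed.

For (ii), let $X$ and $Z$ be objects of a tt-$\infty$-category. The space $\Map(DX,Z)$ is the space of sections of a fibration over $BC_p^{(p-1)}$ with fibre $\Map(X^{\otimes p},Z)$. The base has dimension $p-1$, so every section of the fibrewise $(p-2)$-truncation lifts to a section of the fibration. Thus a class in $[X^{\otimes p},Z]$ extends over $DX$ if and only if it is the value at the base point of a section of the truncated fibration. This condition depends only on the symmetric monoidal homotopy $(p-1)$-category.

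Apply this to the canonical map $X^{\otimes p}\to DX$ in $\C$. Its image under $\Psi$ extends to a map $D(\Psi X)\to\Psi(DX)$, which is pointed when $X$ is. Given a pointed map $(B_n)_\D\to\Psi((B_n)_\C)$, we obtain the pointed composite
\[
(B_{n+1})_\D=D((B_n)_\D)\longrightarrow D\Psi((B_n)_\C)\longrightarrow\Psi((B_{n+1})_\C).\qedhere
\]
\end{proof}

Propositions~\ref{criterion} and~\ref{transport}(ii) have a consequence in which triangles play no part.

\begin{cor}\label{noexact}
Every symmetric monoidal equivalence $h_{p-1}\C\to h_{p-1}\D$ identifies the $L_n^f$-local objects of $\C$ and $\D$, for all $n\geqslant0$.\qed
\end{cor}

\subsection{The invariance theorems}\label{sec:invariance}

For rigidity we need two finer statements. The first concerns thick ideals and does not require $\T$ to have an enhancement.

\begin{thm}\label{thick}
Let $L,L'\colon h\Sp^\omega\to\T$ be matched tt-functors. Then $\langle LF\rangle=\langle L'F\rangle$ for every finite spectrum $F$.
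\end{thm}

\begin{proof}
By the thick subcategory theorem~\cite[Theorem 7]{HS}, we may assume that $F$ has type $n$ with $1\leqslant n<\infty$. Choose $m$, $F_0$, $\xi$ and $N$ as in Lemma~\ref{nilpotence}. Let $\zeta\colon Z\to S^0$ be the fibre of the map $S^0\to F_0$.

We have $L(f_n^{\otimes m})\circ L\zeta=0$. Composing with a pointed map $LB_n^{\otimes m}\to L'B_n^{\otimes m}$ gives $L'(f_n^{\otimes m})\circ L\zeta=0$. So $L\zeta$ factors through $L'\xi$, and therefore $L(\zeta^{\otimes N})\otimes L'F=0$. It follows that $L'F$ is a retract of $L(C)\otimes L'F$, where $C$ is the cofibre of $\zeta^{\otimes N}$.

The map $\zeta$ is a $K(j)$-equivalence for $j<n$, so $C$ has type at least $n$. Hence $C$ lies in the thick subcategory generated by $F$, and $L'F\in\langle LF\rangle$. The other inclusion follows by symmetry.
\end{proof}

In particular, all tt-functors from finite $2$-local spectra to a given tensor-triangulated category induce the same map on Balmer spectra.

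\begin{cor}\label{filtration}
A chromatic tt-equivalence $\Phi\colon h\C\to h\D$ identifies the $L_n^f$-local objects for $n\geqslant0$, and the $T(n)$-local objects for $n\geqslant1$. It induces chromatic tt-equivalences $hL_{T(n)}\C\to hL_{T(n)}\D$.
\end{cor}

\begin{proof}
The condition $Y\otimes F(n+1)_\C=0$ depends only on the ideal $\langle F(n+1)_\C\rangle$. We have $Y\otimes T(n)_\C=0$ if and only if $Y\otimes F(n)_\C$ lies in the localizing tensor ideal generated by $F(n+1)_\C$. This condition depends only on $\langle F(n)_\C\rangle$ and $\langle F(n+1)_\C\rangle$. By Theorem~\ref{thick}, $\Phi$ preserves both conditions.

So $\Phi$ identifies the $T(n)$-acyclic objects, and hence their right orthogonals. It also induces a tt-equivalence between the Verdier quotients by the acyclic objects, which are the homotopy categories of the localizations. The pointed maps between the test objects pass to these quotients.
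\end{proof}

The second statement concerns formal groups. A complex orientable ring spectrum $R$ receives a ring map from $BP$. The ideal $I_n(R)\subseteq\pi_*R$ generated by the image of $I_n$ is independent of this map. We say that $v_i$ is \emph{regular} on $R$ if it acts injectively on $\pi_*R/I_i(R)$.

\begin{thm}\label{ideals}
Let $\Phi\colon h\C\to h\D$ be a chromatic tt-equivalence, and let $Y$ be a ring object of $\C$. Suppose that $UY$ and $U\Phi Y$ are complex orientable, and that every $v_i$ is regular on $UY$. Then the isomorphism $\pi_*Y\cong\pi_*\Phi Y$ carries $I_n(UY)$ onto $I_n(U\Phi Y)$ for all $n$.
\end{thm}

\begin{proof}
For a ring spectrum $R$ and $n\geqslant1$, put
\[
J_n(R)=\bigcup_N\ker\bigl(\pi_*R\to\pi_*(R\otimes B_n^{\otimes N})\bigr).
\]
We have $UY\otimes B_n^{\otimes N}\simeq U(Y\otimes(B_n)_\C^{\otimes N})$, and similarly in $\D$. Since $\Phi$ is chromatic, it identifies $J_n(UY)$ with $J_n(U\Phi Y)$.

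We claim that $J_n(R)=I_n(R)$ whenever $R$ is complex orientable and $v_0,\dots,v_{n-2}$ are regular on $R$. Proposition~\ref{test}(ii) gives $I_n(R)\subseteq J_n(R)$. By Proposition~\ref{test}(i), $J_n(R)$ maps to zero in $R_*P(n)$. Now $R_*BP$ is a polynomial algebra over $\pi_*R$, and the two images of $v_i$ in it agree modulo $I_i$. Regularity therefore gives $R_*P(n-1)=R_*BP/I_{n-1}$. The cofibre sequence for $v_{n-1}$ then shows that $R_*BP/I_n$ injects into $R_*P(n)$. So the kernel of $\pi_*R\to R_*P(n)$ is $I_n(R)$, which proves the claim.

Finally we use induction on $n$. Suppose that the ideals $I_i$ of $UY$ and $U\Phi Y$ agree for all $i<n$. For $i\leqslant n-2$, the two classes $v_i$ generate the same ideal modulo $I_i$. One of them is a non-zero-divisor, so the other is too. The claim then applies to both rings, and their ideals $I_n$ agree.
\end{proof}

\section{Rigidity of Lubin--Tate fixed points}

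We now prove the main theorem. Section~\ref{sec:stabilizer} collects what we need about the stabilizer group. Its main point is that a closed subgroup is determined, up to conjugation and unramified twist, by its action on the graded ring $E_*$. The proof of rigidity follows in Section~\ref{sec:main}.

\subsection{The stabilizer group and its subgroups}\label{sec:stabilizer}

Fix $n\geqslant1$, put $k=\overline{\F}_p$, and let $\Gamma$ be the Honda formal group of height $n$ over $k$. Its endomorphism ring is the maximal order in a central division algebra $\Delta$ of dimension $n^2$ over $\Q_p$. The unit group of this order is $\bS$, and $\bG=\bS\rtimes\Gal(k/\F_p)$. The Frobenius of $k$ acts on $\bS$ as conjugation by a uniformizer of $\Delta$ or its inverse. So the conjugation action on $\bS$ of any element of $\Delta^\times$ is also that of an element of $\bG$.

Let $E$ be the Lubin--Tate spectrum of $(k,\Gamma)$, and let $\m$ be the maximal ideal of $E_0$. We write $\hot$ for the $K(n)$-local tensor product, $E^\vee_*X$ for $\pi_*(E\hot X)$, and $C(-,-)$ for continuous functions. For a $K(n)$-local $\mathbb{E}_\infty$-ring $A$, we write $\hMod(A)$ for the category of $K(n)$-local $A$-modules.

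We use the following standard results. Some of the sources work over $\F_{p^n}$, and the statements over $k$ follow by passing to the colimit of the unramified extensions.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} $E$ is an $\mathbb{E}_\infty$-ring with an action of $\bG$, and $\bG$ is the automorphism group of $E$ as a homotopy ring spectrum. Every even periodic ring spectrum whose formal group is a universal deformation of $\Gamma$ is isomorphic to $E$ as a homotopy ring spectrum~\cite{GH,Rezk}.
\item\label{E2} There is an isomorphism $E^\vee_*E\cong C(\bG,E_*)$, under which $\bG$ acts on the second factor by right translation~\cite{DH}.
\item\label{E3} The Galois group of $L_{K(n)}\Sp$ is $\bG$~\cite[Theorem 10.9]{Mathew}. For $V\subseteq\bG$ open, the corresponding finite cover $E^{hV}$ satisfies $E\hot E^{hV}\simeq\prod_{\bG/V}E$. For $G\subseteq\bG$ closed, $E^{hG}$ is the $K(n)$-local colimit of the $E^{hV}$ with $V\supseteq G$. We have $E^\vee_*E^{hG}=C(\bG/G,E_*)$ and $\pi_*(E\hot_{E^{hG}}E)=C(G,E_*)$~\cite{DH,Rognes}.
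\item\label{E4} The unit of $L_{K(n)}\Sp$ lies in $\langle E\rangle$. This is a form of the Hopkins--Ravenel theorem; see \cite[Section 10]{Mathew}.
\end{enumerate}

\begin{lem}\label{descent}
Let $G\subseteq\bG$ be closed and put $A=E^{hG}$. Then $A\in\langle E\rangle$ in $\hMod(A)$. If $X\in\hMod(A)$ and $M=\pi_*(E\hot_AX)$ is a completed free $E_*$-module, then there is a convergent spectral sequence
\[
H^s_c(G;M_t)\Longrightarrow\pi_{t-s}X,
\]
whose edge map is induced by the unit of $E$.
\end{lem}

\begin{proof}
By \ref{E4} we have $A\in\langle A\hot E\rangle$. The map $A\hot E\to E\hot E$ induces the inclusion $C(\bG/G,E_*)\to C(\bG,E_*)$. The projection $\bG\to\bG/G$ has a continuous section, so the target is a completed free module over the source, on a basis containing $1$. Thus $A\hot E$ is an $A$-module retract of $E\hot E\simeq E\hot_A(A\hot E)$, which lies in $\langle E\rangle$.

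It follows that the Amitsur complex of $A\to E$, tensored with $X$, has a pro-constant Tot-tower with limit $X$~\cite[Section 3]{Mathew}. By \ref{E3}, its homotopy groups form the continuous cochain complex $C(G^\bullet,M)$.
\end{proof}

\begin{lem}\label{recognition}
Let $R$ be a $K(n)$-local $\mathbb{E}_\infty$-ring and let $G\subseteq\bG$ be closed. Suppose that there is a $\bG$-equivariant isomorphism of $E_*$-algebras $E^\vee_*E^{hG}\cong E^\vee_*R$. Then $R\simeq E^{hG}$ as $\mathbb{E}_\infty$-rings.
\end{lem}

\begin{proof}
Let $V\supseteq G$ be open. By \ref{E4}, the space of $\mathbb{E}_\infty$-maps $E^{hV}\to R$ is the totalization of the spaces of maps from $E^{hV}$ to $E^{\hot(\bullet+1)}\hot R$. Since $E\hot E^{hV}$ is a finite product of copies of $E$, each of these spaces is discrete. It is the set of families of orthogonal idempotents in $\pi_0$ of the target which are indexed by $\bG/V$ and have sum $1$.

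The totalization is therefore the equalizer of the first two coface maps. As $\pi_*(E\hot E\hot R)=C(\bG,E^\vee_*R)$, this is the set of $\bG$-equivariant $E_*$-algebra maps $E^\vee_*E^{hV}\to E^\vee_*R$. The given isomorphism thus yields compatible maps $E^{hV}\to R$, and so a map $E^{hG}\to R$. The groups $E^\vee_*E^{hV}$ have dense union in $E^\vee_*E^{hG}$, so this map induces the given isomorphism. It is therefore an equivalence.
\end{proof}

We turn to the action of $\bG$ on $E_*$. The next proof uses canonical lifts, as in Gross~\cite{Gross}.

\begin{lem}\label{eigen}
Let $g,g'\in\bS$, and let $\varphi$ be an automorphism of the graded ring $E_*$ with $\varphi g=g'\varphi$. Then $g$ and $g'$ have the same minimal polynomial over $\Q_p$.
\end{lem}

\begin{proof}
Let $O$ be a complete discrete valuation ring of characteristic zero with residue field $k$. Call $\lambda\in O^\times$ an \emph{eigenvalue} of $g$ if there is a graded ring map $\psi\colon E_*\to O[u^{\pm1}]$, with $|u|=2$ and with $E_0\to O$ local, such that
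\[
\psi(gx)=\lambda^j\psi(x)\qquad\text{for all }x\in E_{2j}.
\]
Precomposition with $\varphi^{\pm1}$ shows that $g$ and $g'$ have the same eigenvalues. For the same reason, so do any two elements of $\bS$ which are conjugate in $\bG$. Such conjugates also have the same minimal polynomial.

Suppose that $\lambda$ is an eigenvalue of $g$. After conjugating by a Galois element, we may assume that $\psi$ is the identity on residue fields. Then $\psi$ classifies a deformation $\widetilde\Gamma$ of $\Gamma$ to $O$ which is fixed by $g$. This means that $g$ lifts to an automorphism of $\widetilde\Gamma$. Since $E_2$ is the module of invariant differentials, the lift acts on the Lie algebra by $\lambda^\epsilon$. Here $\epsilon=\pm1$ depends only on the convention for the action. Reduction $\mathrm{End}(\widetilde\Gamma)\to\mathrm{End}(\Gamma)$ is injective, and the derivative $\mathrm{End}(\widetilde\Gamma)\to O$ is a map of $\Z_p$-algebras. So $\lambda^\epsilon$ is a root of the minimal polynomial of $g$.

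Every $g$ has an eigenvalue. Indeed, choose a maximal subfield $K\subseteq\Delta$ containing $g$. The Lubin--Tate formal $\mathcal{O}_K$-module~\cite{LT} has height $n$. Over the ring of integers $O$ of the completed maximal unramified extension of $K$, it is therefore a deformation of $\Gamma$. This gives an embedding $K\to\Delta$ under which every element of $\mathcal{O}_K$ lifts to that deformation. By the Skolem--Noether theorem, the embedding is conjugate to the inclusion. So a $\bG$-conjugate of $g$ lifts, and has an eigenvalue.

The minimal polynomials of $g$ and $g'$ are irreducible and have a common root, so they are equal.
\end{proof}

\begin{defn}\label{twist}
Let $G\subseteq\bG$ be closed. An \emph{unramified twist} of $G$ is the image of a continuous injective homomorphism $\rho\colon G\to\bG$ which is the identity on $G\cap\bS$ and commutes with the projection to $\Gal(k/\F_p)$.
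\end{defn}

\begin{rem}\label{notwist}
If $G\subseteq\bS$, then $G$ is its only unramified twist. The same holds if $G\cap\bS$ contains its centralizer in $\bS$, and in particular if $G\supseteq\bS$. Indeed, $\rho(g)g^{-1}$ always lies in $\bS$ and centralizes the normal subgroup $G\cap\bS$. So in this case $\rho(G)\subseteq G$. Equality follows because $\rho(G)$ contains $G\cap\bS$ and has the same image as $G$ in the Galois group.
\end{rem}

\begin{prop}\label{subgroups}
Let $G\subseteq\bG$ be closed and let $\rho\colon G\to\bG$ be a homomorphism. Suppose that $\varphi$ is an automorphism of the graded ring $E_*$ with $\varphi g=\rho(g)\varphi$ for all $g\in G$. Then $\rho$ is continuous and injective, and $\rho(G)$ is conjugate to an unramified twist of $G$.
\end{prop}

\begin{proof}
An element of $\bG$ which acts trivially on $E_*$ lies in $\bS$, and it is trivial by Lemma~\ref{eigen}. So the compact group $\bG$ embeds in the automorphism group of $E_*$, with the topology of pointwise $\m$-adic convergence. Since $\varphi$ preserves $\m$, conjugation by $\varphi$ is continuous. Hence $\rho$ is continuous and injective.

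The automorphism group of $k$ is abelian, so $\rho$ commutes with the projection to it. In particular $\rho$ maps $G_0=G\cap\bS$ into $\bS$. By Lemma~\ref{eigen}, $\rho$ preserves the reduced trace $\mathrm{trd}$ on $G_0$.

Let $\Delta_1$ and $\Delta_2$ be the $\Q_p$-spans of $G_0$ and $\rho(G_0)$. They are finite-dimensional subalgebras of $\Delta$, and hence division algebras. Suppose that $\sum a_gg=0$ in $\Delta_1$, and put $y=\sum a_g\rho(g)$. Then $\mathrm{trd}(yz)=0$ for all $z\in\Delta_2$. If $y\neq0$, taking $z=y^{-1}$ gives $n=0$ in $\Q_p$, which is false. So $\rho|_{G_0}$ extends to an algebra map $\Delta_1\to\Delta$.

By the Skolem--Noether theorem, this map is conjugation by an element of $\Delta^\times$. After conjugating $\rho$ by an element of $\bG$, it is therefore the identity on $G_0$. This conjugation does not change the projection to the Galois group.
\end{proof}

\subsection{The rigidity theorem}\label{sec:main}

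\begin{thm}\label{main}
Let $G\subseteq\bG$ be closed and let $\D$ be a tt-$\infty$-category.
\begin{enumerate}[label=(\roman*)]
\item If there is a chromatic tt-equivalence $h\hMod(E^{hG})\to h\D$, then $\D$ is symmetric monoidally equivalent to $\hMod(E^{hG'})$ for an unramified twist $G'$ of $G$.
\item The same holds with $\Mod$ in place of $\hMod$.
\end{enumerate}
\end{thm}

Together with Proposition~\ref{transport} and Remark~\ref{notwist}, this gives the following.

\begin{cor}\label{rigid}
Let $G\subseteq\bG$ be closed. Suppose that $G\subseteq\bS$, or that $G\cap\bS$ contains its centralizer in $\bS$. Then $\Mod(E^{hG})$ and $\hMod(E^{hG})$ are strongly tt-rigid at level $p-1$. In particular, they are strongly tt-rigid when $p=2$.\qed
\end{cor}

We prove part (i) first.

\begin{strat}\label{strat}
Put $A=E^{hG}$ and $\C=\hMod(A)$, and let $\Phi\colon h\C\to h\D$ be a chromatic tt-equivalence. Regard $E$ as a commutative algebra in $\C$. Let $E'$ be the ring spectrum $U\Phi E$, and let $R$ be the $\mathbb{E}_\infty$-ring $U\unit_\D$. The proof has three steps.
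\begin{enumerate}
\item Show that $E'$ is Lubin--Tate theory, and identify the action of $G$ on it.
\item Show that $\D$ is the category of $K(n)$-local $R$-modules.
\item Compute $E^\vee_*R$ by descent in $\C$, and so identify $R$.
\end{enumerate}
\end{strat}

The next three lemmas use the notation of Strategy~\ref{strat}.

\begin{lem}\label{step1}
There is an isomorphism of homotopy ring spectra $E'\cong E$. Under it, the action of $G$ on $E'$ is given by a continuous injection $\rho\colon G\to\bG$ whose image is conjugate to an unramified twist of $G$.
\end{lem}

\begin{proof}
We have $\pi_*E'\cong E_*$, so $E'$ is even periodic and complex orientable. By Theorem~\ref{ideals}, $I_n(E')$ is generated by $\m$, and $I_{n+1}(E')$ is the unit ideal. The formal group of $E'$ therefore has height exactly $n$ over $k$, and so is a deformation of $\Gamma$.

This deformation is classified by a local map $E_0\to\pi_0E'\cong E_0$ which is bijective on residue fields. The map carries $I_n(E)$ to a generating set of $I_n(E')$, so the image of $\m$ generates $\m$. By completeness it is surjective, and a surjective endomorphism of a Noetherian ring is bijective. The deformation is thus universal, and $E'\cong E$ by \ref{E1}.

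The group $G$ acts on the ring object $E$ of $h\C$, and hence on $E'$. By \ref{E1} this action is given by a homomorphism $\rho\colon G\to\bG$. The composite $\varphi\colon E_*\cong\pi_*E'\cong E_*$ satisfies $\varphi g=\rho(g)\varphi$, so Proposition~\ref{subgroups} applies.
\end{proof}

\begin{lem}\label{step2}
The ring $R$ is $K(n)$-local, and $U$ induces a symmetric monoidal equivalence $\D\simeq\hMod(R)$.
\end{lem}

\begin{proof}
We first show that every mapping spectrum $\map(X,Y)$ of $\D$ is $K(n)$-local. By Lemma~\ref{descent} we have $\unit_\D\in\langle\Phi E\rangle$. So $\map(X,Y)$ lies in the thick subcategory generated by the spectra $\map(X,\Phi E\otimes Z)$ with $Z\in\D$. These are homotopy modules over $E'\cong E$, and hence $\map(X,Y)$ is $E(n)$-local.

The category $\C$ has no nonzero $L_{n-1}^f$-local objects. By Corollary~\ref{filtration} neither does $\D$, so $(L_{n-1}^fS^0)_\D=0$. Therefore the spectrum of maps from $L_{n-1}^fS^0$ to $\map(X,Y)$ is zero. An $E(n)$-local spectrum with this property is $K(n)$-local~\cite[Section 7]{HoSt}.

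It follows that $\Sp\to\D$ factors through a symmetric monoidal functor on $L_{K(n)}\Sp$, with right adjoint $U\colon\D\to L_{K(n)}\Sp$. This right adjoint is conservative, because $\pi_*\Phi X\cong\pi_*X$.

We next show that it preserves coproducts. In any tt-$\infty$-category, the objects $Z$ for which $\pi_*(Z\otimes-)$ preserves coproducts form a thick tensor ideal, and $\Phi$ identifies these ideals. The ideal in $\C$ contains $F(n)_\C$. By Theorem~\ref{thick}, the ideal in $\D$ contains $F(n)_\D$. Tensoring with $F(n)$ is conservative on $K(n)$-local spectra and carries $K(n)$-local coproducts to ordinary ones. So $U$ preserves coproducts, and hence all colimits.

The projection formula for $U$ holds for the unit of $L_{K(n)}\Sp$. It therefore holds for all objects, since the unit generates under shifts and colimits. A symmetric monoidal left adjoint whose right adjoint is conservative, preserves colimits and satisfies the projection formula exhibits its target as the category of modules over the image of the unit~\cite[Proposition 5.29]{MNN}. This gives the result.
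\end{proof}

\begin{lem}\label{step3}
We have $R\simeq E^{h\rho(G)}$ as $\mathbb{E}_\infty$-rings.
\end{lem}

\begin{proof}
Choose $X\in\C$ with $\Phi X\cong E_\D$. By Lemma~\ref{step2}, $\Phi$ identifies the unit map $\pi_*X\to\pi_*(E\hot_AX)$ with the map
\[
E^\vee_*R\longrightarrow E^\vee_*E'
\]
induced by the ring map $R\to E'$. This is a $\bG$-equivariant map of $E_*$-algebras, where $\bG$ acts on the first factor.

By Lemma~\ref{step1} and \ref{E2}, the module $M=\pi_*(E\hot_AX)$ is $C(\bG,E_*)$, and $G$ acts on it by right translation through $\rho$. It is a completed free module over the homotopy of either factor, and the two $\m$-adic topologies agree because $I_n$ is invariant. So Lemma~\ref{descent} applies to $X$.

A continuous section of $\bG\to\bG/\rho(G)$ shows that $M$ is a coinduced $G$-module. Its higher continuous cohomology vanishes, and the spectral sequence gives
\[
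E^\vee_*R\xrightarrow{\ \cong\ }M^G=C(\bG/\rho(G),E_*)=E^\vee_*E^{h\rho(G)}.
\]
We conclude by Lemma~\ref{recognition}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Conjugate subgroups have equivalent fixed points, so part (i) follows from Lemmas~\ref{step1}, \ref{step2} and~\ref{step3}.

For (ii), let $\Phi\colon h\Mod(A)\to h\D$ be a chromatic tt-equivalence. The unit of $\D$ is a compact generator, so $\D\simeq\Mod(R)$ with $R=U\unit_\D$~\cite[Proposition 7.1.2.7]{HA}. Every $A$-module is $E(n)$-local, so $L_{T(n)}\Mod(A)=\hMod(A)$, and this subcategory contains the unit. By Corollary~\ref{filtration}, $\unit_\D$ lies in $L_{T(n)}\D$, and there is a chromatic tt-equivalence $h\hMod(A)\to hL_{T(n)}\D$. Thus $R$ is the endomorphism ring of the unit of $L_{T(n)}\D$. By part (i) it is $E^{hG'}$ for an unramified twist $G'$.
\end{proof}

Finally, we assemble the heights. For $p=2$ this last step could also be taken from \cite[Corollary 4.11]{BRW}.

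\begin{cor}\label{En}
For every prime $p$ and every $n\geqslant1$, the categories $L_{K(n)}\Sp$ and $L_n\Sp$ are strongly tt-rigid at level $p-1$.
\end{cor}

\begin{proof}
The first category is the case $G=\bG$ of Corollary~\ref{rigid}. For the second, let $hL_n\Sp\to h\D$ be a tt-equivalence of level $p-1$. It is chromatic by Proposition~\ref{transport}. As before $\D\simeq\Mod(R)$, and $R$ is $L_n^f$-local by Corollary~\ref{filtration}.

For $1\leqslant i\leqslant n$, the same corollary gives a chromatic tt-equivalence $hL_{K(i)}\Sp\to hL_{T(i)}\D$. Theorem~\ref{main}(i) at height $i$ then shows that $L_{T(i)}R\simeq L_{K(i)}S^0$ as $\mathbb{E}_\infty$-rings. In particular the unit $S^0\to R$ is a $K(i)$-equivalence. It is also a rational equivalence, since $\pi_*R\otimes\Q\cong\pi_*L_nS^0\otimes\Q=\Q$.

The fracture squares
\[
L_i^fR\simeq L_{T(i)}R\times_{L_{i-1}^fL_{T(i)}R}L_{i-1}^fR
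\]
show by induction on $i$ that $R=L_n^fR$ is $E(n)$-local. Hence $R\simeq L_nS^0$, and $\D$ is symmetric monoidally equivalent to $L_n\Sp$.
\end{proof}

\end{document}
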